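\documentclass{amsart}

\title[Bounded Orbits]{Bounded Orbits of Volume Preserving Automorphisms of $\mathbb{C}^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\overline{\mathbb{Q}}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\pe}{\mathrel{+}=}
\newcommand{\e}{\epsilon}

\begin{document}

\begin{abstract}
We prove that, for all sufficiently large $k$, almost every orbit of a
generic volume preserving automorphism of $\CC^k$ is bounded. In
particular ergodicity is not generic, although a generic automorphism is
known to be chaotic and to have dense stable manifolds. The reason is a
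stability phenomenon that replaces KAM theory in the complex domain: there
is an open set of automorphisms each of which keeps most of the volume of
a polydisk inside that polydisk forever. These maps are infinitely
renormalizable, and each renormalization makes a perturbation smaller.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ belong to the group $\Aut_1(\CC^k)$ of holomorphic automorphisms
with Jacobian determinant $1$, and let $K_f$ be the set of points whose
forward orbit is bounded. We want to know how large $K_f$ is when $f$ is
generic in the compact-open topology.

From the topological point of view it is small. Forn\ae ss and Sibony
\cite{fs} proved that for $k\ge2$ the set $K_f$ generically has empty
interior. Their work also shows that a generic $f$ has a dense orbit, see
\cite{al1}. Peters, Vivas and Wold \cite{pvw} used their theorem to find
a hyperbolic fixed point with a dense stable manifold. Arosio and
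L\'arusson \cite{al1}, \cite{al2} extended these results to Stein manifolds
with the volume density property. They also proved that generically every
periodic point is a saddle whose transverse homoclinic points are dense.

Much less is known about volume. For generic holomorphic
symplectomorphisms almost every orbit is recurrent \cite{fs2}, but this
does not tell whether these orbits are bounded. Real dynamics offers two
models. A generic volume preserving homeomorphism is ergodic \cite{ou},
\cite{pr}, whereas for smooth maps KAM theory gives persistent bounded sets
of positive volume. The results above all point to the first model.
Moreover KAM tori have no volume in the complex domain, and rotation
domains disappear under perturbation. This leaves three questions.

\noindent (a) Does $K_f$ generically have volume zero?

\noindent (b) Is a generic $f$ ergodic for Lebesgue measure?

\noindent (c) Can every bounded invariant set of positive volume be
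destroyed by a small perturbation?

In high dimension the answer to all three is negative, and for (a) the
opposite extreme holds.

\begin{theorem}\label{generic}
There is an integer $k_0$ such that for every $k\ge k_0$ the following
holds. For all $f$ in a dense $G_\delta$-subset of $\Aut_1(\CC^k)$, the
full orbit of Lebesgue almost every point is bounded. The ergodic
automorphisms are nowhere dense in $\Aut_1(\CC^k)$.
\end{theorem}

So for a generic $f$ the points with a dense orbit form a residual set of
measure zero. Theorem \ref{generic} will follow from our answer to (c).
We write $\triangle$ for the open unit polydisk and normalize
$\Vol(\triangle)=1$.

\begin{theorem}\label{robust}
Let $k\ge k_0$ and $\delta>0$. There are a polynomial automorphism
$W\in\Aut_1(\CC^k)$ and an $\e>0$ such that every holomorphic map
$f:\triangle\to\CC^k$ with Jacobian $1$ and $\|f-W\|_\triangle<\e$ satisfies
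$$
\Vol\{z\mid f^n(z)\in\triangle\text{ for all }n\ge0\}>1-\delta .
$$
\end{theorem}

The number $k_0$ comes from the number of tapes of a universal reversible
Turing machine. We have not tried to make it small, and the questions
remain open in low dimensions, in particular in $\CC^2$.

The idea of the proof is as follows. We construct piecewise polynomial
maps $G_m$, each of which permutes small cells that fill almost all of
$\triangle$. While a cell travels around its cycle, its position runs a
computer program. The program applies to the content of the cell a
sequence of shears whose composition approximates $G_{m+1}$. If $G_m$ is
perturbed by $\e$, the return map changes to first order by a sum along
the cycle. We arrange that this sum is, up to a negligible term, a change
of coordinates, whatever the perturbation. This is possible because a
holomorphic perturbation is very nearly a polynomial of bounded degree on
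a small set, and one cycle can visit that set many times in different
orientations. The return map is then an $\e^{3/2}$-perturbation of
$G_{m+1}$, and the argument repeats.

Several ideas are borrowed from other subjects. Hierarchies of machines
that simulate and correct one another are due to G\'acs \cite{ga}, see also
\cite{drs}. The encoding of Turing machines by piecewise affine maps is
Moore's \cite{mo}. Cancelling first order errors along Euler paths in
Cayley graphs, and concatenating such paths, are methods of quantum control
\cite{vk}, \cite{kv}, \cite{kl}. We also use Bennett's reversible
computation \cite{be}, the commutator method of Ben-Or and Cleve \cite{bc},
Runge's pushing of poles and Prouhet's way of cancelling polynomials by
digit sums.

Section 2 contains the algebra of the cancellation, and Section 3 an
approximation theorem of Anders\'en--Lempert type with bounds. The maps
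$G_m$ are built in Section 4. We prove Theorem \ref{robust} in Section 5
and Theorem \ref{generic} in Section 6. Throughout, $k\ge10$.

\section{Errors That Cancel}

For an automorphism $\gamma$ and a vector field $Y$ put
$\gamma^*Y=(\mathrm d\gamma)^{-1}Y\circ\gamma$. Suppose that
$g_0,\dots,g_{n-1}$ are applied in this order, and let
$\gamma_t=g_{t-1}\circ\dots\circ g_0$. If each $g_t$ is replaced by
$g_t\circ(\Id+Y_t)$, then to first order $\gamma_n$ is replaced by
$\gamma_n\circ(\Id+\sum_t\gamma_t^*Y_t)$. We call the $Y_t$ the
\emph{noise} and $\sum_t\gamma_t^*Y_t$ the \emph{error}. If the noise is a
\emph{coboundary}, $Y_t=g_t^*\Psi_{t+1}-\Psi_t$, then the error is
$\gamma_n^*\Psi_n-\Psi_0$.

Let $V_d$ be the space of divergence free polynomial vector fields of
degree at most $d$. Its homogeneous parts are irreducible and pairwise
non-isomorphic representations of $\Gamma=SL_k(\QQ)$. Hence the $\QQ$-span
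$\mathcal A_d$ of the operators $\gamma^*$, $\gamma\in\Gamma$, consists of
all operators on $V_d$ that are defined over $\QQ$ and preserve the
homogeneous parts. For even $M$ let $H_M\subset\Gamma$ be the finite group
of monomial matrices whose non-zero entries are $M$-th roots of unity.

\begin{lemma}\label{average}
If $d<M-1$ and $Y\in V_d$, then $\sum_{h\in H_M}h^*Y=0$.
\end{lemma}
\begin{proof}
The sum is invariant under $H_M$. A monomial $z^a\partial_j$ is invariant
under the diagonal subgroup only if the entries of $a-e_j$ are congruent
modulo $M$. They lie in $[-1,M-2]$, so they are equal. Using also the even
permutations, we see that the sum has the form
$\sum_lc_l(z_1\cdots z_k)^l\mathcal E$, where
$\mathcal E=\sum z_j\partial_j$. Its divergence is
$\sum_lk(l+1)c_l(z_1\cdots z_k)^l$, so all $c_l$ vanish.
\end{proof}

The next lemma is an algebraic relative of the averaging theorem of
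\cite{sz}.

\begin{lemma}\label{sums}
Let $\mathcal M$ be a finite dimensional $\mathcal A_d$-module, and let
$E_1,E_2,\dots$ be a sequence every tail of which generates $\mathcal M$.
For all large $n$, every element of $\mathcal M$ has the form
$\sum_{j=1}^n\gamma_j^*E_j$ with $\gamma_j\in\Gamma$.
\end{lemma}
\begin{proof}
Fix $i$, and let $X_n$ be the set of sums $\sum_{j=i}^n\gamma_j^*E_j$. It
is constructible and irreducible, and its dimension is constant for
$n\ge n_1$, say. For $j>n_1$ the Zariski closures then satisfy
$\overline X_j=\overline X_{j-1}+\gamma^*E_j$ for every $\gamma$. So
$\overline X_{n_1}$ is invariant under translation by all differences
$\gamma^*E_j-\tilde\gamma^*E_j$ with $j>n_1$, and hence by their linear
span. By Lemma \ref{average} this span contains $\mathcal A_dE_j$ for
$j>n_1$, so it is $\mathcal M$. Thus $X_{n_1}$ is Zariski dense. Now use two
consecutive ranges of indices: the sum of two dense constructible sets is
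the whole space.
\end{proof}

In particular, for all large $n$ every element of $\mathcal A_d$ is a sum of
exactly $n$ operators $\gamma^*$.

We will use Margulis' vanishing theorem \cite[Chapter IX]{ma}: an
irreducible lattice in a connected semisimple Lie group of real rank at
least two, with finite center and no compact factors, has trivial first
cohomology in every finite dimensional real representation. It applies to
$SL_k(\mathcal O)$, where $\mathcal O$ is the ring of integers of a number
field $K$. It follows that $H^1(SL_k(K),V_d)=0$. Indeed, if a cocycle
vanishes on $SL_k(\mathcal O)$, then its value at $g$ is fixed by the
Zariski dense group $SL_k(\mathcal O)\cap g^{-1}SL_k(\mathcal O)g$, and so
it is zero.

\begin{lemma}\label{linear}
Let $S\subset\Gamma$ be finite and $d,n\ge0$. There are words $w_a$
$(a\in S)$ of a common length, with letters in $\Gamma$ and with product
$a$, that have the following property. Suppose that a letter $g$ in
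position $t$ carries the noise $Y_g(t)$, where each $Y_g$ is a $V_d$-valued
polynomial of degree at most $n$. Then the error of $w_a$ is
$a^*\Psi^+-\Psi^-$, where $\Psi^\pm\in V_d$ depend linearly on the noise and
do not depend on $a$.
\end{lemma}
\begin{proof}
Let first $n=0$. Regard the error of a word as an element of the free
$\mathcal A_d$-module on symbols $y_g$, $g\in\Gamma$. Modulo the submodule
generated by the errors of the words with product $1$, we have
$y_{g'g}=y_g+g^*y_{g'}$. The quotient is a direct sum of copies of
homogeneous parts of $V_d$. We apply the vanishing of $H^1$, for a field $K$
that contains the entries of $S$, to the finitely many summands in which
some $y_a$ with $a\in S$ is non-zero. This gives an element $\psi$ of the
free module such that for each $a\in S$
\begin{equation}\label{flow}
a^*\psi-\psi=y_a+\sum_j\gamma_j^*(\text{error of }r_j),
\end{equation}
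where the $r_j$ are words with product $1$. Here Lemma \ref{sums} was used
to write the coefficients as sums of operators $\gamma_j^*$.

Consider the directed graph on $\Gamma$ with an edge of weight
$\gamma^*y_g$ from $\gamma$ to $g\gamma$. The right side of \eqref{flow} is
the weight of the edge from $1$ to $a$ together with closed paths based at
the $\gamma_j$. Let $H=H_M$ with $M>d+1$. We add the paths
$h\to\gamma_jh\to h$ for all $j$ and all $h\in H$, and one edge $h\to h'$
for all $h,h'\in H$. By Lemma \ref{average} the added weight is zero. The
resulting multigraph is connected, and it is balanced apart from the edge
from $1$ to $a$. An Euler path from $1$ to $a$ is therefore a word with
error $a^*\psi-\psi$.

We can add $|H|$ to the length by putting a loop with the letter $1$ at
each point of $H$. For any large $p$ we can add $p(1+2|H|)$, by putting
loops at $p$ points $\gamma$ with $\sum\gamma^*=0$ and joining them to $H$ as
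before. So all large lengths occur, and the case $n=0$ is proved with
$\Psi^+=\Psi^-$.

For $n>0$ take words that work in degree $n-1$, and substitute for their
letters words of length $L$ that work in degree $0$. Let $\Psi(j)$ be the
value of $\psi$ on the constant noise $Y(jL)$. The word substituted for a
letter $g$ in position $j$ has error $g^*\Psi(j+1)-\Psi(j)+Y'_g(j)$, where
$Y'_g$ is a polynomial of degree less than $n$. The coboundaries telescope,
and the induction hypothesis applies to $Y'$.
\end{proof}

A \emph{flowchart} is a finite directed graph along whose edges a point
$z\in\CC^k$ travels. Its nodes are of three sorts.

A \emph{gate} has one incoming and one outgoing edge, and applies a map to
$z$. This map is either affine, with Jacobian $1$ and algebraic
coefficients, or equal to $s(z)=z+z_2^2e_1$. One gate is marked and called
the \emph{port}. Its map is the identity.

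A \emph{split} has one incoming edge and carries a \emph{test}. A test
consists of a set $I$ of at most two coordinates, a radius $r$, finitely
many centers $c\in(4r\ZZ)^I\subset\CC^k$, and an outcome
$\beta(c)\in\{0,1,2,\dots\}$ for each center. The point must satisfy
$|z_i-c_i|\le r/2$ $(i\in I)$ for some center $c$, and it leaves unchanged
by the edge numbered $\beta(c)$.

A \emph{merge} is a split run backwards: the point must arrive by the edge
numbered $\beta(c)$.

Edges that are never used may be omitted. A test is \emph{basic} if
$I=\{1\}$, $r=1/4$, the centers are $0,e_1,\dots,n_0e_1$ and
$\beta(je_1)=j$, where $n_0$ is fixed. A \emph{noise of degree $J$} on a
flowchart assigns a field in $V_J$ to each gate. To each split or merge and
each of its outcomes it assigns a field $Y(c,z)$ that is divergence free in
$z$ and polynomial of degree at most $J$ in $(c,z)$. Every run then has an
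error, which is a polynomial vector field.

\begin{proposition}\label{correct}
Let $F$ be a flowchart with only basic tests, and fix $J$. There is a
$\theta>0$, independent of the maps at the gates of $F$, for which the
following holds. Consider the runs of $F$ that stay in a given ball and
satisfy $\|z-c\|\le\theta$ at every test. There is a flowchart $\hat F$,
with an edge $\hat q$ and a vector $a_q$ for each edge $q$ of $F$, such
that:

\noindent (a) A step of such a run from $(q,z)$ to $(q',z')$ is simulated
by a run of $\hat F$ of bounded length from $(\hat q,z+a_q)$ to
$(\hat q',z'+a_{q'})$. The port of $\hat F$ is passed only in the simulation
of the port of $F$, once, at a fixed translate of $z$.

\noindent (b) For every noise of degree $J$ on $\hat F$, the error of this
simulation is $g^*\Psi_{q'}-\Psi_q$, where $g$ is the map applied by the
step. At the port there is an additional term $Z$. The fields $\Psi_q$ and
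$Z$ are polynomial of bounded degree and depend linearly on the noise. Each
$\Psi_q$ has constant divergence, and $Z$ is divergence free.
\end{proposition}
\begin{proof}
We label the edges of flowcharts by distinct positive integers. The
\emph{kind} of a step is its map if it passes an ordinary gate. The other
kinds are the port, a split with a given outcome, and a merge with a given
outcome. We describe five replacements, each of which builds on the earlier
ones. To get $\hat F$ they are applied to $F$ in the opposite order. In the
first three steps the only maps allowed are $s$, the translation
$\tau(z)=z+e_1$ and the elements of $\Gamma$. The letter $d$ denotes bounds
that depend only on $J$.

\medskip
\emph{Step 1. Any labelled flowchart with basic tests can be simulated so
that a step of kind $\kappa$ from label $x$ to label $x'$ has error
$Y_\kappa(x,x')$, where $Y_\kappa$ is a $V_d$-valued polynomial of degree at
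most $d$.}

A \emph{register} stores an integer $x$ as a summand $Kx$ in one
coordinate, where the integer $K$ is so large that tests of radius $K/4$
can read $x$. We use registers in $z_3$ and $z_4$. Between steps they hold
the current label and $0$. A \emph{loop} consists of a merge whose test
recognizes the first passage, a split whose test recognizes the last, and a
fixed translation that leads back from the split to the merge.

First split according to the label, with one branch for each kind, except
that all splits share a branch in which the basic test is then performed.
Now every branch belongs to one kind, and on it $x\mapsto x'$ is an
injective function. Three loops change the registers from $(x,0)$ to
$(x,x')$, to $(0,x')$ and to $(x',0)$, by unit steps. Then we apply the gate.
A linear gate is applied as a product of elementary matrices. Before each
factor a loop moves the register to a coordinate that the factor does not
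involve, and a last loop brings it back. Finally a basic merge joins the
branches that belong to merges, and a merge that reads $x'$ joins all
branches.

Each passage through a node contributes a polynomial of degree at most $J$
in $z$, $x$, $x'$ and the loop counter. Summing over a loop raises the
degree by one, and pulling back by $s$ leaves it at most $2J+3$.

\medskip
\emph{Step 2. Modulo a coboundary, we can moreover arrange that a linear
gate $g$ from $q$ to $q'$ has error $g^*D(q,q')$, with one polynomial $D$ of
degree at most $d$ for all $g$.}

Apply Lemma \ref{linear} to the set of linear gates, with $n=d$, and let
$L$ be the length of the words. Relabel each edge $q$ as $(L+1)q$. Replace
a linear gate $g$ by the word $w_g$, with the consecutive labels
$(L+1)q,\dots,(L+1)q+L$, followed by an identity gate that leads to
$(L+1)q'$. By Step 1 the error is
$$
g^*\Psi^+(q)-\Psi^-(q)+g^*Y_{\Id}\big((L+1)q+L,(L+1)q'\big),
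$$
where $\Psi^\pm$ are polynomials in $q$. We subtract the coboundary
$g^*\Psi^-(q')-\Psi^-(q)$ from all steps. The errors of the other kinds
remain polynomials in $(q,q')$, after increasing $d$.

\medskip
\emph{Step 3. We can arrange that linear gates have no error.}

Replace a linear gate $a$ from $q$ to $q'$ by a chain of linear gates with
unused interior labels $q_1,\dots,q_{n+1}$, where $q_{j+1}=2^{q_j}$. Let the
partial products be $1,\gamma_1,\dots,\gamma_n,a$. The error is
$$
D(q,q_1)+\sum_{j=1}^n\gamma_j^*D(q_j,q_{j+1})+a^*D(q_{n+1},q').
$$
Every infinite set of points $(t,2^t)$ with $t\in\mathbb N$ is Zariski dense
in the plane. So every tail of the sequence of linear maps
$D\mapsto D(q_j,q_{j+1})$ generates the same module as all evaluations at
integer points. By Lemma \ref{sums} we can choose $n$ and the $\gamma_j$ so
that the error vanishes for every $D$.

\medskip
\emph{Step 4. Modulo a coboundary, we can arrange that $s$ and all affine
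gates have no error.}

Let $g=\exp X$ be $\tau$ or $s$, so that $X=z_2^n\partial_1$ with $n=0$ or
$2$. We only use $g$ between labels $t$ and $t+1$, and we write $Y(t)$ for
its error.

Let $P\subset\Gamma$ be the stabilizer of $X$. We claim that the
$P$-invariant divergence free polynomial fields are the multiples of $X$.
The group $P$ contains all elements that fix the vector $e_1$ and the
function $z_2$. These act transitively on each hyperplane
$z_2=\mathrm{const}\ne0$, and those that also fix a generic point $z$ have
the span of $e_1$ and $z$ as their common fixed space. So an invariant
field has the form $u(z_2)\partial_1+v(z_2)\mathcal E$. Its divergence is
$kv+z_2v'$, whence $v=0$. Invariance under
$\mathrm{diag}(\lambda^n,\lambda,\lambda^{-n-1},1,\dots,1)$ proves the
claim. It follows that the left ideal of $\mathcal A_d$ generated by the
operators $p^*-1$, $p\in P$, contains $1-\Pi$, where $\Pi\in\mathcal A_d$ is
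a projection onto the line of $X$.

Choose $\iota\in\Gamma$ with $\iota^*X=-X$. The map $p^{-1}gp$ followed by
$\iota^{-1}g\iota$ is the identity, with error
$$
E_{p,t,t'}=p^*Y(t)+g^*\iota^*Y(t').
$$
The $\mathcal A_{2d+1}$-module generated by these linear functions of $Y$
contains the differences $(p^*-1)Y(t)$, and therefore contains
$(1-\Pi)Y(t)$ for every integer $t$. Take a sequence of triples with
distinct unused labels and $t'=2^t$, in which every $p\in P$ occurs
infinitely often. By Lemma \ref{sums}, a chain of linear conjugates of these
identities has error $-(1-\Pi)Y(t)$, for any prescribed $t$. Followed by $g$
at an unused label $t$, it gives $g$ with error $\Pi Y(t)=\lambda(t)X$. Here
$\lambda$ is a polynomial of degree at most $d$.

Do this for $d+1$ labels $t_j$, and take the non-zero rational numbers
$c_j$ for which $\sum c_j\lambda(t_j)=\lambda(0)$ holds for all such
polynomials. Then $\sum c_j=1$. Diagonal conjugations turn the $j$-th copy
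of $g$ into $\exp(c_jX)$, and the product of these is $g$ with error
$\lambda(0)X$. This no longer depends on any label.

So $s$ now always has the same error $\mu z_2^2\partial_1$. We have
$s^*\mathcal E-\mathcal E=-z_2^2\partial_1$ and
$\tau^*\mathcal E-\mathcal E=\partial_1$, and linear maps fix $\mathcal E$.
After subtracting the coboundary of $-\mu\mathcal E$, the gate $s$ has no
error, while $\tau$ acts to first order as the translation by $ae_1$, for
some $a=1+\lambda$. From linear conjugates of $s$ and $\tau$ we compose the
map that adds to $z_1$ the quantity
$$
2a-\tfrac12(z_2+a)^2-\tfrac12(z_2-a)^2+z_2^2=2a-a^2=1-\lambda^2 .
$$
This is $\tau$ with no first order error. Every other non-zero algebraic
translation is conjugate to $\tau$ under $\Gamma$.

\medskip
\emph{Step 5. We can arrange that tests have no error.}

Put an identity gate on every edge of $F$, and label the result. Consider a
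split or merge, and an outcome with center $c$. It has error
$Y_\kappa(q,q')$. On the edge that belongs to this outcome we insert $n$
further nodes of the same kind, each with only one edge on either side and
with unused labels $(q_j,2^{q_j})$. We conjugate the $j$-th of them by the
affine gate $z\mapsto c+\gamma_j(z-c)$. In coordinates centered at $c$ the
total error is $Y_\kappa(q,q')+\sum\gamma_j^*Y_\kappa(q_j,2^{q_j})$, and by
Lemma \ref{sums} we can make it vanish for every $Y_\kappa$. The $\gamma_j$
depend only on $d$ and the labels. The inserted tests have the intended
outcome if $\|z-c\|\le\theta$, where $\theta$ is small in terms of the
$\gamma_j$.

Only the error of the port is left, and we call it $Z$.
\end{proof}

\section{Short Words}

In this section $\ell$ is a large integer and $b=2^\ell$. A quantity is
\emph{moderate} if its modulus is at most $\ell^{O(1)}$. We write
$z_i\pe\phi$ for the shear that adds to $z_i$ a function $\phi$ of the other
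variables. The \emph{letters} are the finitely many shears
$$
z_i\pe c,\qquad z_i\pe cz_j,\qquad z_i\pe cz_jz_l
\qquad\big(j,l\ne i,\ \ c\in\{\pm\tfrac12,\pm\tfrac{\sqrt{-1}}2\}\big).
$$

A finite family of sets in $\CC^k$ is \emph{sortable} if it has one member,
or if it can be cut into two sortable subfamilies in the following way. In
some coordinate the projections of all members lie in a disk of radius
$r\in[b^{-2},2]$, and a real line separates the projections of the two
subfamilies and has distance at least $r\ell^{-O(1)}$ from both. The
exponent is to be the same for all cuts.

A piecewise map $G$, equal to $G_i$ on the \emph{piece}
$P_i\subset\triangle$, is \emph{admissible} if the following hold. The
number of pieces is moderate. The families $\{P_i\}$ and $\{G_i(P_i)\}$ are
sortable. Each $G_i$ is a composition of a moderate number of shears of the
three forms above, with arbitrary moderate coefficients $c$, and all
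intermediate images of $P_i$ are of moderate size.

\begin{proposition}\label{compile}
For an admissible $G$ there is a word $W$ in the letters, of moderate
length, such that $\|W-G\|\le2^{-\ell^2}$ on the pieces. Every initial
subword maps the pieces into a ball of radius $2^{(\log\ell)^{O(1)}}$. Given
access to the cuts and to the digits of the coefficients, any letter of $W$
can be computed in space $(\log\ell)^{O(1)}$.
\end{proposition}

We first recall the method of \cite{bc}. A \emph{formula} is a binary tree
of sums and products whose leaves are variables or the constants
$\pm\frac12,\pm\frac{\sqrt{-1}}2$.

\begin{lemma}\label{formula}
Let $\phi$ be a formula of depth $O(\log\ell)$ that does not involve
$z_1,z_2,z_3$. Then $z_1\pe\phi$ is a word of moderate length. If a point
and the values of all subformulas at it are bounded by $R\ge2$, then its
intermediate images are bounded by $R^{O(\log\ell)}$.
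\end{lemma}
\begin{proof}
For distinct $i,j\le3$ let $E_{ij}(\phi)$ be the shear $z_i\pe\phi z_j$. We
have $E_{ij}(\phi+\psi)=E_{ij}(\phi)E_{ij}(\psi)$ and
$E_{ij}(\phi\psi)=[E_{il}(\phi),E_{lj}(\psi)]$. So $E_{12}(\phi)$ is a word
of length $4^{O(\log\ell)}$. Every initial subword acts on $(z_1,z_2,z_3)$ as
a product of $O(\log\ell)$ elementary matrices with entries bounded by $R$.
Finally, $z_1\pe\phi$ is a commutator of $E_{12}(\phi)$ and $z_2\pe1$.
\end{proof}

\emph{Proof of Proposition \ref{compile}.} Let $n$ be three times the number
of pieces, $R=2^{\lceil\log\ell\rceil^2}$ and $p_j=Re^{2\pi ij/n}$. A set of
moderate size is \emph{at place $j$} when it has been translated by
$(p_j,\dots,p_j)$. Let $\chi_j$ equal $1$ on the disk of radius $R/(100n)$
about $p_j$, and $0$ on the corresponding disks about the other points
$p_{j'}$. On these disks $\frac1n\sum_{t<n}(w/p_j)^t$ is within $1/100$ of
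$\chi_j(w)$. Applying $y\mapsto3y^2-2y^3$ to it $O(\log\ell)$ times gives a
formula within $2^{-\ell^A}$ of $\chi_j$, for any fixed $A$. Here and below,
constants are replaced by dyadic approximations with a moderate number of
digits. These are formulas of depth $O(\log\ell)$.

A \emph{move} is a map $z_i\pe\chi_j(z_l)\phi(z)$ with $l\ne i$, where $\phi$
is a polynomial of degree at most $4$ in at most two variables, with
coefficients of size $R^{O(1)}$. In our use the \emph{controlling}
coordinate $z_l$ will always lie in the disks of half the above radius.
Moves have Lipschitz constants $R^{O(1)}$ on the sets that we consider. So
by Lemma \ref{formula}, with $A$ large, it is enough to write $G$ as a
composition of a moderate number of moves and translations.

Moves can apply a shear to the set at one place, in the local coordinates
$z_i-p_j$, without affecting the other places. They can also transfer a set
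from place $j$ to an empty place $j'$. We move one coordinate under the
control of $\chi_j$, and then the others under the control of $\chi_{j'}$ of
that coordinate.

The main point is to perform a cut, that is, to send one of the two
subfamilies at place $j$ to an empty place $j'$. Rename the coordinates so
that the cut is in $z_1$, and write $x,a,a'$ for the first three local
coordinates. The following moves are controlled by $z_6$. Translate, rotate
and magnify $x$, in $O(\ell)$ bounded steps that are compensated in $z_4$,
so that $|x|\le2$ and the cut is $\mathrm{Re}\,x=0$. Then
$|\mathrm{Re}\,x|\ge\delta$ with $1/\delta$ moderate. Let $T\ge\ell n/\delta$
be a moderate integer, and let $\nu=T^{-B}$, where $B$ is a large absolute
constant. Contract $a$ and $a'$ to size $\nu^3$, again compensating in
$z_4$.

Define $\tilde x=x+O(1/T)$ by $1/(\tilde x+iT)=1/(iT)+x/T^2$, and put
$$
y_t=\frac1{\tilde x+iT-it\nu},\qquad 0\le t\le 2T/\nu .
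$$
Then $y_{t+1}=\mu(y_t)$ with $\mu(y)=y/(1-i\nu y)$, and
\begin{equation}\label{sign}
\sum_t\nu y_t=\int_{-T}^T\frac{d\tau}{\tilde x-i\tau}+O(1/T)
=\pi\,\mathrm{sign}(\mathrm{Re}\,x)+O(1/T).
\end{equation}
Let $\mu_\pm$ be the Taylor polynomials of degree $4$ of $\mu^{\pm1}$. Apply
$a\pe1/(iT)+x/T^2$, and then repeat the three operations
$$
a'\pe\mu_+(a),\qquad a\pe-\mu_-(a'),\qquad(a,a')\mapsto(a',-a).
$$
Write $(y_t+u_t,v_t)$ for the value of $(a,a')$ after $t$ rounds. As long as
$|u_t|,|v_t|\le\nu^{3/2}$ we have
$$
u_{t+1}=\mu'(y_t)u_t+v_t+O(\nu^4T^{O(1)}),\qquad
v_{t+1}=v_t/\mu'(y_t)+O(\nu^4T^{O(1)}),
$$
with absolute exponents. Products of consecutive factors
$\mu'(y_t)=(y_{t+1}/y_t)^2$ telescope, so they and their inverses are at
most $T^{O(1)}$. By induction $|v_t|\le\nu^3T^{O(1)}$ and
$|u_t|\le\nu^2T^{O(1)}$ for all $t$, provided $B$ is large.

In each round we add $(p_{j'}-p_j)\nu a/2\pi$ to $z_5$, and we add
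$(p_{j'}-p_j)/2$ once. By \eqref{sign}, $z_5$ ends within $O(R/T)$ of
$p_{j'}$ if $\mathrm{Re}\,x>0$, and of $p_j$ if $\mathrm{Re}\,x<0$. Now apply
$z_7\pe(p_{j'}-p_j)\chi_{j'}(z_5)$. Undo all the earlier moves, none of
which involves $z_7$. Then move the remaining coordinates under the control
of $\chi_{j'}(z_7)$. This completes the cut.

To obtain $G$, translate everything to place $0$ and cut until each $P_i$
has its own place. Apply $G_i$ there. After transferring the sets
$G_i(P_i)$ to the appropriate places, run the sorting of the family
$\{G_i(P_i)\}$ backwards.

Each letter of the resulting word is addressed by $O(\log\ell)$ bits, and is
determined by the digits of numbers that are given by the formulas above.
Arithmetic on numbers with a moderate number of digits, including iterated
sums and products and the approximation of roots of unity, is done by
uniform circuits of depth $(\log\ell)^{O(1)}$. Hence it needs only space
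$(\log\ell)^{O(1)}$ \cite{bo}. \hfill$\Box$

\medskip

We also record a version without bounds. Call a finite family of compact
sets \emph{separable} if it has one member, or if it consists of two
separable subfamilies lying in $\{\mathrm{Re}\,f_1>0\}$ and
$\{\mathrm{Re}\,f_1<0\}$ for some $f=(f_1,\dots,f_k)\in\Aut_1(\CC^k)$.

\begin{corollary}\label{runge}
If $G_i\in\Aut_1(\CC^k)$, and the families $\{P_i\}$ and $\{G_i(P_i)\}$ are
separable, then the map equal to $G_i$ on $P_i$ is a uniform limit of
elements of $\Aut_1(\CC^k)$.
\end{corollary}
\begin{proof}
By Anders\'en's theorem \cite{an}, compositions of polynomial shears are
dense in $\Aut_1(\CC^k)$. Repeat the proof above with $R$ sufficiently large
and with arbitrary polynomials $\phi$. Before each cut apply an
approximation of $f$ at the place concerned, and undo it afterwards.
\end{proof}

\section{A Self-Reproducing Machine}

For a large integer $m$, the \emph{level}, put
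$$
\ell=\ell_m=\lceil(4/3)^m\rceil,\quad b=2^\ell,\quad\eta=m^{-2},\quad
\rho=4^{-\lceil\sqrt\ell\rceil},\quad H=H_{2\ell^3}.
$$
Note that $|H|$ is moderate. All asymptotic notation refers to
$m\to\infty$. The integer $J$ will be fixed in Section 5, depending only on
$k$.

\subsection*{The computer}
We first describe one flowchart $F$, which does not depend on $m$. It has a
number of stacks, each of which occupies a coordinate $z_i$ and a partner
coordinate $z_{i'}$. There are also three \emph{work} coordinates. Pushing a
symbol $d\in\{1,\dots,n_0\}$ is the gate
$(z_i,z_{i'})\mapsto(d+\vartheta z_i,z_{i'}/\vartheta)$, where $\vartheta>0$
is a small rational number. Popping is the inverse gate. The travelling
point has the form
$$
z=a+\rho\,\Theta u .
$$
Here the bounded vector $a$ encodes the contents of the stacks, and $\Theta$
is a positive diagonal matrix of determinant $1$ that depends on their
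heights. We call $u$ the \emph{payload}. The heights will be $\ell^{o(1)}$
and we will have $\|u\|\le2^{\ell^{o(1)}}$, so that $\rho\Theta u$ tends to
$0$. Temporary exceptions occur in the work coordinates, but there $z$ will
stay bounded by $2$.

The top symbol of a stack, or $0$ if it is empty, is read by a basic test.
Before the test we apply a linear gate that moves $z_i$ to the first
position and multiplies all other coordinates by $\vartheta$, except for the
partner, which takes up the Jacobian. We undo this gate afterwards. So the
point is within $O(\vartheta)$ of the center at every test.

A reversible Turing machine is a flowchart of this type, as in \cite{mo}. A
tape is a pair of stacks, the scanned symbols select the next transition,
and by reversibility they also identify the previous one, which provides
the merges. By \cite{be}, a computation in space $S$ can be performed in
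space $O(S^2)$ by a reversible machine that keeps its input and leaves only
the output in addition. We apply this to a universal machine.

The memory of $F$ is a tuple $(e,m,t,v',v'')$, where $e$ is a program. The
strings $v'$ and $v''$ have their own stacks, in the coordinates $z_1$ and
$z_2$. The flowchart repeats the following cycle. It runs $e$ on the memory
to obtain an \emph{instruction}. It splits according to the instruction,
executes it, merges, and runs the computation backwards. Then it computes
the next memory by $e$. It erases the old memory by running backwards the
computation, also by $e$, of the old memory from the new one, and it moves
the new memory into place.

There are finitely many instructions. One passes the port. Others apply one
of a fixed list of maps to the work coordinates. The remaining ones
exchange, with a sign, the payload in a work coordinate and the payload in
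another coordinate. If the latter belongs to a stack or its partner, the
stack is first emptied onto a spare stack and restored afterwards.

Any letter can be applied to the payload by $O(\ell)$ instructions. Bring
the coordinates involved to the work coordinates, which we call
$w_1,w_2,w_3$. Linear letters do not depend on the scale $\rho$. By
polarization, quadratic letters reduce to $w_1\pe c\rho^{-1}w_2^2$, which is
the conjugate of $w_1\pe cw_2^2$ by a power of $\mathrm{diag}(1,2,\frac12)$.
The translation $w_1\pe c\rho$ is a commutator of $w_2\pe1$ and
$w_1\pe c\rho w_2$, and the latter is the conjugate of $w_1\pe cw_2$ by a
power of $\mathrm{diag}(2,\frac12,1)$. The payload is magnified by at most
$\rho^{-1/2}$ in this process, so the work coordinates stay bounded by $2$.

This defines $F$. We let $k_0\ge10$ be at least the number of coordinates
that it uses, and we fix $k\ge k_0$. Since $\theta$ in Proposition
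\ref{correct} does not depend on the gates, we can choose $\vartheta$ so
small that the proposition applies. We fix the resulting flowchart
$\hat F$, and an even integer $J'$ larger than $J$ and than the degree of
$Z$. None of these depend on $e$ or $m$.

The strings $v'$ and $v''$ will each encode $J'$ elements of $H$, by codes
of a fixed length $O(\log\ell)$. Put $v=(v',v'')\in H^{2J'}$, and let $h(v)$
be the product of its entries. The port will be passed when $t=0$, and the
point of $\hat F$ is then
\begin{equation}\label{port}
a(v)+\Lambda u,\qquad a(v)=a_0+\xi(v')e_1+\xi(v'')e_2 .
\end{equation}
The vector $a_0$ and the positive diagonal matrix $\Lambda=\rho\Theta$ depend
only on $e$ and $m$. The function $\xi$ is \emph{additive}, by which we mean
that it is a sum of terms each depending on one entry. Its values are real
and at least $\ell^{-O(1)}$ apart.

\subsection*{The cells}
We need round cells, because they have to be rotated.

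\begin{lemma}\label{packing}
The open unit square contains disjoint closed disks of total area
$1-O(\eta)$ that can be isolated by successive straight cuts. Their number,
their inverse radii and their inverse distances to the cuts and to the
boundary are at most $\exp(O(\log^2\eta))$.
\end{lemma}
\begin{proof}
Let $n=\lceil\eta^{-2}\rceil$, and circumscribe a regular $n$-gon about the
inscribed disk. From a grid of mesh $n^{-2}$ keep the squares that lie
outside the polygon and miss the $n$ lines through its sides. Shrink the
disk and these squares by the factor $1-1/n$. They are separated by cutting
along the $n$ lines and then along grid lines. The area lost is $O(1/n)$,
and the squares have total area less than $1/2$. Repeat the construction in
each square, for $\lceil\log_2(1/\eta)\rceil$ rounds.
\end{proof}

For our $\eta$ these bounds are $\ell^{o(1)}$. Take the cubes of a grid of
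mesh $\eta$ that lie in $(1-\eta)\triangle$. Reserve one of them, and shrink
the others by the factor $1-\eta$. Let $Q$ be a shrunken cube. In each of the
$2k$ real directions, replace the side of $Q$ by its two end intervals of
relative length $(1-\ell^{-2})/2$, and continue in the same way for $\ell$
generations. This leaves $b^{2k}$ small cubes, the \emph{blocks}.

A block is a product of $k$ squares. Divide the first and the second into
$|H|^{J'}$ equal squares, indexed by $v'$ and $v''$ respectively. We use the
entries as digits, so that the position of a square is an additive function
of its index. Fill these squares, and the other $k-2$ factors of the block,
with the disks of Lemma \ref{packing}. A \emph{cell} is a product of $k$ such
disks, each shrunk by the factor $1-\eta$. Its \emph{type}
$\mathbf n=(n_1,\dots,n_k)$ records which disk of the packing is used in
each coordinate. A cell of type $\mathbf n$ is a translate of
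$\Lambda_{\mathbf n}\triangle$, where $\Lambda_{\mathbf n}$ is a positive
diagonal matrix whose $j$-th entry is $b^{-1+o(1)}$ and depends only on $j$
and $n_j$. For each type there is one cell for every block and every $v$.
The cells are disjoint and have total volume $1-O(\eta)$.

\subsection*{The map $G_m$}
Besides the cubes $Q$ we use a moderate number of \emph{chambers}. Each is a
region with its own origin, and maps between chambers are written relative
to these origins. All chambers have size at most $b^{-1/2+o(1)}$, except that
some are as wide as $Q$ in the coordinate $z_2$. We place them in the
reserved cube, equally spaced in the direction of $\mathrm{Re}\,z_1$. The
pieces of $G_m$ are the interiors of the sets listed below.

\emph{Gates.} For each pair $(Q,\mathbf n)$ we build a copy of $\hat F$. Each
edge gets a chamber. In all chambers of this copy, the point $z$ is
represented by $\Lambda_{\mathbf n}\Lambda^{-1}z$, and we describe the pieces
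in the coordinate $z$. Let $\Delta=b^{1/8}\triangle$. For a gate $g$ other
than the port, the piece $\Delta$ in the incoming chamber is mapped by $g$ to
the outgoing chamber.

\emph{Tests.} Consider a split with data $I,r,\beta$. Choose a set $I'$ of
$|I|$ other coordinates and one more coordinate $z_o$. Let $D$ be the
polydisk with radius $r$ in the coordinates $I$ and with a large constant
radius in the others, so that $z-c\in\frac12\overline D$ whenever the test is
used. We let $H$ act on $D$ through the diagonal identification of $D$ with
$\triangle$. Let $H^0\subset H$ be the subgroup that leaves the coordinates
$I$ alone, and let $\sigma\in H$ exchange $I$ and $I'$ up to sign and fix the
other coordinates. The set $H^0\sigma$ generates $H$. An Euler circuit in its
Cayley graph gives a sequence
$$
h_0=1,\qquad h_{t+1}=g_t\sigma h_t,\qquad g_t\in H^0,
$$
of period $n=|H||H^0|$ that visits all elements of $H$ equally often. For an
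outcome $\beta$ and $t=j+pn$, with $0\le j<n$ and $0\le p<J$, put
$$
\kappa_{\beta,t}=(\ell n)^\beta b^{1/6}
\Big(1-\big(1+\tfrac jn\big)e^{2\pi ip/J}\Big)e_o ,
$$
and put $\kappa_{\beta,nJ}=0$. We have $\kappa_{\beta,0}=0$, and the points
with $0<t<nJ$ are at distance at least $b^{1/6}\ell^{-O(1)}$ from $0$ and
from each other. We use new chambers $U$ and $U_\beta$ and the following
pieces.

\noindent (T1) The piece $\Delta$ in the incoming chamber is mapped to $U$
by the identity.

\noindent (T2) For each center $c$, take $c+D\subset U$ and enlarge its
radius in $z_o$ to $b^{1/2}$. This piece is mapped to $U_{\beta(c)}$ by
$z\mapsto c+\sigma(z-c)$.

\noindent (T3) For $t<nJ$, the piece $\kappa_{\beta,t}+\Delta\subset U_\beta$
is mapped by $z\mapsto\kappa_{\beta,t+1}+g_t(z-\kappa_{\beta,t})$. It goes to
$U$, unless $t=nJ-1$, when it goes to the chamber of the outgoing edge
$\beta$.

A point $z$ that enters the test visits $U$ at the positions
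\begin{equation}\label{visits}
c+\kappa_{\beta(c),t}+h_t(z-c),\qquad0\le t<nJ,
\end{equation}
and leaves unchanged by the correct edge. For a merge we take the inverses
of these maps.

\emph{Storage.} The port is replaced by a journey through all the blocks of
$Q$. The pieces for this journey are shared by all types, and all maps are
translations. A block has a binary address $\alpha'$ in the coordinate $z_2$
and an address $\alpha$ in the other coordinates. We list the digits one
coordinate after another, from coarse to fine, alternating between the real
and imaginary directions. Let $[w]$ be the box of the construction that
corresponds to an initial string $w$. We use the adding machine
$[1^j0]\to[0^j1]$ twice, with two chambers $Q'$ and $Q''$.

\noindent (S1) In $Q$ the pieces are the $\alpha$-boxes $[1^j0]$ and
$[1\dots1]$, multiplied by the whole $z_2$-square of $Q$ enlarged by a margin
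$b^{-1/2}$. The former are mapped to $[0^j1]$. The last one is mapped to
$Q'$, centered at the origin.

\noindent (S2) In $Q'$ the pieces are the $\alpha'$-boxes $[1^j0]$ and
$[1\dots1]$, multiplied by disks of radius $b^{-1/2}$ about $0$ in the other
coordinates. The former are mapped to $[0^j1]$ in $Q''$. The last one is
mapped to the first unloading chamber, centered at the origin.

\noindent (S3) In $Q''$ there is one piece, a centered copy of the last piece
of (S1). It is mapped to the $\alpha$-box $[0\dots0]$ of $Q$.

\noindent (S4) Unloading takes $k$ steps, through chambers indexed by the
initial parts of $\mathbf n$. In step $j$ the pieces are the unshrunk disks
of the $j$-th factor of a centered block, multiplied by disks of radius
$b^{-1/2}$ about $0$ in the other coordinates. A piece with index $n_j$ is
mapped from the chamber $(n_1,\dots,n_{j-1})$ to the chamber
$(n_1,\dots,n_j)$. Its $j$-th coordinate is translated so that the center of
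the disk goes to the $j$-th coordinate of
$\Lambda_{\mathbf n}\Lambda^{-1}a(v)$, which is determined by the disk. The
chamber $\mathbf n$ is that of the edge leaving the port in the copy
$(Q,\mathbf n)$.

\noindent (S5) Loading uses the inverses of the maps in (S4), with new
chambers, starting from the edge that enters the port. It ends by mapping a
centered copy of the last piece of (S2) to the $\alpha'$-box $[0\dots0]$ of
$Q''$.

A point \eqref{port} with $u\in\triangle$ thus visits, once each, the cells
of $Q$ with the given $\mathbf n$ and $v$, and comes back unchanged on the
other side of the port.

This completes the definition of $G_m$, which makes sense for any string
$e$ once $m$ is large. The map is admissible. Indeed, cubes and chambers are
separated by coordinate hyperplanes. Within a cube or a chamber, the pieces
and their images are sorted by the gaps between the blocks, by the cuts of
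Lemma \ref{packing}, by vertical lines between the values of $\xi$ or between
the centers $c$, or by parallel lines in a direction that keeps the points
$\kappa_{\beta,t}$ at distance $b^{1/6}\ell^{-O(1)}$ from each other. The
maps that are not translations act on pieces of size at most
$b^{-1/2+o(1)}$. Up to translations they are conjugates of bounded linear
maps by diagonal matrices with entries $b^{o(1)}$, or, on pieces of size
$b^{-7/8+o(1)}$, conjugates of $s$ by
$\mathrm{diag}(1,\lambda,\lambda^{-1},1,\dots,1)$ with
$\lambda=b^{1/2+o(1)}$. We apply the diagonal matrices in $\ell$ equal steps.

The same arguments apply to the $b^{-5}$-neighborhoods of the pieces. Let
$W_m$ be the word that Proposition \ref{compile} gives for these
neighborhoods.

\subsection*{The program}
Write $h(v)$ as a product of boundedly many linear shears with bounded
coefficients. Lemma \ref{formula} gives a word whose product is a linear map
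$\tilde h(v)$ within $2^{-\ell^2}$ of $h(v)$. Consider the following cyclic
list of instructions:

\begin{quote}
For each $v\in H^{2J'}$ in turn, apply $\tilde h(v)$ to the payload, pass the
port, and apply $\tilde h(v)^{-1}$. After the last $v$, apply $W_{m+1}$.
\end{quote}

We index the list by pairs $(t,v)$, padding it with identities, so that $t$
runs through an interval of moderate length and the port is passed at
$t=0$. The integer $t$ is written without leading zeros, so the definition
of $G_m$ does not depend on the length of this interval.

There is one algorithm that computes from $(e,m,t,v)$ the current
instruction, the next memory and the previous memory, and that for fixed $e$
needs space $\ell^{o(1)}$. Indeed, the pieces and cuts of $G_{m+1}$ are
addressed by $O(\log\ell)$ bits. The packing has $\ell^{o(1)}$ members. Euler
circuits are found in polylogarithmic parallel time \cite{av}, and hence in
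polylogarithmic space. All coefficients are explicit arithmetic expressions
in rational numbers, fixed algebraic numbers and roots of unity of moderate
order. Proposition \ref{compile} does the rest.

The algorithm receives $e$ as input, so its text does not depend on $e$. We
now let $e$ be this text. For large $m$ the stacks then have heights
$\ell^{o(1)}$, and $G_m$ executes the list above.

\section{Renormalization}

Let $X_m$ be the union of the pieces of $G_m$, and let $\e_m=2^{-N\ell_m}$.
Denote by $\mathcal G_m$ the set of holomorphic maps $g:X_m\to\CC^k$ with
Jacobian $1$ and $\|g-G_m\|\le\e_m$.

\begin{proposition}\label{renormalize}
There are $N$ and $J$ such that the following holds for all large $m$. Let
$g\in\mathcal G_m$. For each $(Q,\mathbf n)$ there are an integer $T$ and a
chart $\phi$, defined near $\overline\triangle$, such that
$$
\phi^{-1}\circ g^T\circ\phi\in\mathcal G_{m+1}.
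$$
For each cell of type $\mathbf n$ in $Q$ there is a $t\le T-2$ such that
$g^t\circ\phi$ maps $X_{m+1}$ injectively into this cell, with constant
Jacobian $(1+O(\eta))\det\Lambda_{\mathbf n}$.
\end{proposition}
\begin{proof}
Write $\e=\e_m$ and $W=W_{m+1}$. The letter $C$ denotes exponents that depend
only on $k$. Implied constants, and how large $m$ must be, may depend on all
the fixed data.

Let $X'$ be the $b^{-8}$-neighborhood of $X_{m+1}$. Since
$\ell_{m+1}\le\frac32\ell$, the conclusions of Proposition \ref{compile} hold
for $W$ on $X'$. Let $A_0(u)$ be the point with payload $u$ at the start of
the list of instructions, in the copy $(Q,\mathbf n)$. All points of
$A_0(X')$ have the same itinerary under $G_m$. So $A_t=G_m^t\circ A_0$ is the
restriction of a polynomial automorphism with Jacobian
$\det\Lambda_{\mathbf n}$. The list is completed after $T\le b^{3k}$ steps,
and $A_T=A_0\circ W$. The set $A_t(X')$ has distance at least $b^{-2}$ from the
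boundary of its piece.

On a piece with map $G$ write $g=G\circ(\Id+Y)$, so that $Y=O(b^C\e)$. Shrink
the piece by $b^{-3}$. By the Cauchy estimates and the condition on the
Jacobian, $\mathrm{div}\,Y=O(b^C\e^2)$. The piece is a product of convex
sets, so we can subtract from the first component of $Y$ a primitive of
$\mathrm{div}\,Y$ in $z_1$. At the cost of $O(b^C\e^2)$ we may therefore assume
that $Y$ is divergence free. Let $Y_t$ be the field of the piece visited at
time $t$.

The maps $A_t$ are bounded on $X'$. On the neighborhood of half the size,
their first two derivatives are therefore $O(b^C)$. Since
$\det\Lambda_{\mathbf n}\ge b^{-2k}$, so is $(\mathrm dA_t)^{-1}$. Hence
$A_{t+1}^{-1}\circ g\circ A_t=\Id+A_t^*Y_t+O(b^C\e^2)$, where $A_t^*Y_t$ and its
derivative are $O(b^C\e)$. If $N$ is large we can compose these maps, and on
the $b^{-9}$-neighborhood of $X_{m+1}$ we get
\begin{equation}\label{first}
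A_t^{-1}\circ g^t\circ A_0=\Id+\sum_{j<t}A_j^*Y_j+O(b^C\e^2),\qquad t\le T.
\end{equation}

We now compute the sum for $t=T$. Call a term \emph{negligible} if it is
$O(b^{C-J/10}\e)$. Pulling back by the $A_j$ and summing over $j$ preserves
this property. By Lemma \ref{average} and the expansion in homogeneous
polynomials, every divergence free field $Y$ on $(1+\eta/2)\triangle$
satisfies
\begin{equation}\label{analytic}
\Big\|\sum_{h\in H}h^*Y\Big\|_\triangle\le2^{-\ell^2}\sup\|Y\| .
\end{equation}

\emph{The pieces (T2).} One passage through a test makes the visits
\eqref{visits} to a single piece. Fix $j$ and let $t=j+pn$ with $0\le p<J$.
Then $h_t=h_j$, and the points $\kappa_{\beta,t}$ form a regular $J$-gon of
radius $b^{1/6+o(1)}$, whose center $\kappa_*$ does not depend on $j$. The
piece has radius $b^{1/2}$ in the direction $z_o$. So the mean of
$Y(c+\kappa_{\beta,t}+\cdot)$ over $p$ equals $Y(c+\kappa_*+\cdot)$, up to a
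negligible term. The $h_j$ run evenly through $H$, so by \eqref{analytic} the
whole passage is negligible. Merges are treated in the same way.

\emph{The gates and the pieces (T1), (T3).} These pieces, and those of the
inverse maps in a merge, are translates of $\Delta$. The orbit stays at a
bounded distance from their centers. Up to a negligible term we may
therefore replace $Y$ by its Taylor polynomial of degree $J$. In a test, the
position relative to the center of such a piece is $c+h(z-c)$, where $h$
depends on the piece but not on $c$. So one passage contributes a polynomial
of degree at most $J$ in $(c,z)$ that depends only on the node and the
outcome. These pieces thus define a noise of degree $J$ on $\hat F$, with
coefficients $O(b^C\e)$. By Proposition \ref{correct} their total
contribution is
$$
W^*\Psi-\Psi
$$
together with the terms $Z$ at the port. Here $\Psi$ is a polynomial field of
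bounded degree, with constant divergence and with coefficients $O(b^C\e)$.

\emph{The storage and the terms $Z$.} Fix one moment of the journey
(S1)--(S5), and sum over $v$. In (S1), (S3) and the first step of (S4), the
piece does not depend on $v''$, and it extends for at least $b^{-1/2}/2$
around the cell in the direction $z_2$. In (S2) and the other steps of (S4)
the same is true with $v'$ and $z_1$. Each step of (S5) behaves like its
counterpart. Consider the first case, the second being symmetric, and fix
$v'$. The position is
$$
a+\zeta(v'')e_2+\Lambda_{\mathbf n}\tilde h(v)u,
$$
where $a$ is fixed and $\zeta$ is additive, with terms of size at most
$b^{-1+o(1)}$. Up to negligible terms we may replace $\tilde h(v)$ by $h(v)$,
and $Y$ by its Taylor polynomial of degree $J$ in $\zeta$. We are left with
sums
$$
\sum_{v''}\zeta(v'')^n\,h(v)^*Y^{(n)},\qquad n\le J,
$$
where the fields $Y^{(n)}$ are divergence free on $(1+\eta/2)\triangle$ and of
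size $O(b^{C+n/2}\e)$. Expand the power $\zeta^n$. Since $n<J'$, each term is
independent of some entry of $v''$. As this entry runs through $H$, so does
$h(v)$. By \eqref{analytic} the sum is negligible. The same argument applies
to the terms $Z$, by \eqref{port} and because $\deg Z<J'$.

We have shown that the sum in \eqref{first} for $t=T$ is $W^*\Psi-\Psi$, up to
a negligible term. Let $\psi$ be the time one map of $\Psi$ on $2\triangle$.
It equals $\Id+\Psi+O(b^C\e^2)$ and has constant Jacobian $1+O(b^C\e)$. With
$\phi=A_0\circ\psi$ we obtain on $X_{m+1}$
$$
\|\phi^{-1}\circ g^T\circ\phi-G_{m+1}\|\le
b^C\big(\e^2+b^{-J/10}\e\big)+2^{-\ell^2}.
$$
The exponent $C$ does not depend on $N$ or $J$. We fix $N\ge2C+2$ and then
$J\ge10N$. For large $m$ the right side is less than
$\e^{3/2}\le\e_{m+1}$. The map has Jacobian $1$, so it belongs to
$\mathcal G_{m+1}$.

Finally, each cell of type $\mathbf n$ in $Q$ contains $A_t(X')$ for some
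$t\le T-2$. By \eqref{first}, the map $A_t^{-1}\circ g^t\circ\phi$ is within
$O(b^C\e)$ of the identity on the $b^{-10}$-neighborhood of $X_{m+1}$. So it
is injective on $X_{m+1}$ and maps this set into $X'$.
\end{proof}

\begin{corollary}\label{trapped}
For every $\delta>0$ there is an $m$ such that, for every
$g\in\mathcal G_m$, the points whose forward orbit stays in $X_m$ have volume
greater than $1-\delta$.
\end{corollary}
\begin{proof}
Let $a_m(n)$ be the infimum over $g\in\mathcal G_m$ of the volume of the set
on which $g^n$ is defined. The cells lie in $X_m$, so $a_m(1)\ge1-cm^{-2}$
for a constant $c$. Suppose that the $n$-th iterate of
$\phi^{-1}\circ g^T\circ\phi$ is defined at $u$, and that $t\le T-2$. Then at
least $nT-t\ge n+1$ iterates of $g$ are defined at $g^t(\phi(u))$. Summing
over all cells and increasing $c$, we get
$$
a_m(n+1)\ge(1-cm^{-2})\,a_{m+1}(n).
$$
Hence $a_m(n)\ge\prod_{j\ge m}(1-cj^{-2})$ for all $n$. This product tends to
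$1$ as $m\to\infty$, and the sets on which $g^n$ is defined decrease with $n$.
\end{proof}

\emph{Proof of Theorem \ref{robust}.} Take a large $m$ as in Corollary
\ref{trapped}, and put $W=W_m$ and $\e=\e_m/2$. Since
$2^{-\ell^2}<\e_m/2$, the restriction of $f$ to $X_m$ belongs to
$\mathcal G_m$. \hfill$\Box$

\section{Generic Automorphisms}

It remains to catch the orbits that leave a large cube and to close them up
through a copy of $G_m$. For a closed cube $B$ centered at the origin and
$\delta>0$, let $\mathcal V(B,\delta)$ be the interior of the set of
$f\in\Aut_1(\CC^k)$ with $\Vol(B\setminus K_f)<\delta$.

\begin{proposition}\label{dense}
The set $\mathcal V(B,\delta)$ is dense.
\end{proposition}
\begin{proof}
Enlarging $B$ makes $\mathcal V(B,\delta)$ smaller. So it is enough to show
that it meets every set of the form $\mathcal U=\{f\mid\|f-f_0\|_B<\e\}$. Let
$\mu(f)$ be the volume of the set of points whose forward orbit stays in $B$.
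Let $\delta'>0$ be small, and choose $f\in\mathcal U$ with
$\mu(f)<\inf_{\mathcal U}\mu+\delta'$.

For $n\ge2$ let $E_n$ be the open set of points $z\notin B$ such that
$f^{-1}(z),\dots,f^{-(n-1)}(z)$ lie in the interior of $B$ and
$f^{-n}(z)\notin B$. Since $f$ preserves volume, almost every point whose
backward orbit stays in $B$ also has its forward orbit in $B$. Therefore
$$
\sum_n(n-1)\Vol(E_n)=\Vol(B)-\mu(f).
$$

Take a fine grid of which $B$ is a union of cubes. Choose finitely many
slightly shrunken cubes $C_j$ of this grid, each contained in some $E_n$,
that account for all but $\delta'$ of this sum. The corresponding sets
$f^{-n}(C_j)$ are disjoint and lie outside $B$. Using a much finer grid and
Lemma \ref{packing}, we fill most of them with disjoint closed polydisks
$D_i$. Write $n_i$ for the value of $n$ that belongs to $D_i$. We can arrange
that
$$
\sum_i(n_i-1)\Vol(D_i)\ge\Vol(B)-\mu(f)-2\delta'.
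$$
The family formed by $B$ and the $D_i$ is separable: cut just outside the
faces of $B$, then along the grid, and then as in Lemma \ref{packing}. The
family formed by $B$ and the sets $f^{n_i}(D_i)$ is also separable. Indeed,
we can first isolate $B$ and the cubes $C_j$, and the members inside one
$C_j$ are the image of a separable family under an iterate of $f$.

Take $m$ as in Corollary \ref{trapped}, for $\delta'$. Let $L_i$ be an affine
map of $\overline\triangle$ onto $D_i$, and put $\phi_i=f^{n_i}\circ L_i$. By
Corollary \ref{runge} there is a $\psi\in\Aut_1(\CC^k)$ that is arbitrarily
close to the identity on $B$ and to $L_i\circ G_m\circ\phi_i^{-1}$ on
$\phi_i(X_m)$. If the approximation is good enough, then every $g$ in a
neighborhood of $f\circ\psi$ lies in $\mathcal U$ and has the following two
properties. The sets $g^j(\phi_i(X_m))$ with $0<j<n_i$ lie in $B$, and
$$
\phi_i^{-1}\circ g^{n_i}\circ\phi_i\in\mathcal G_m .
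$$

By Corollary \ref{trapped}, a subset of $\phi_i(X_m)$ of volume at least
$(1-\delta')\Vol(D_i)$ is mapped into itself by $g^{n_i}$, and so lies in
$K_g$. These subsets are disjoint and lie outside $B$. Hence their images
under $g^j$, $0<j<n_i$, are disjoint subsets of $B\cap K_g$, and none of their
points stays in $B$ forever. Since $\mu(g)\ge\mu(f)-\delta'$, we get
$$
\Vol(B\cap K_g)\ge\mu(f)-\delta'+(1-\delta')\big(\Vol(B)-\mu(f)-2\delta'\big).
$$
For small $\delta'$ this exceeds $\Vol(B)-\delta$.
\end{proof}

\emph{Proof of Theorem \ref{generic}.} Let the cubes $B_j$ increase to
$\CC^k$. By Proposition \ref{dense} and Baire's theorem,
$\bigcap_j\mathcal V(B_j,1/j)$ is a dense $G_\delta$-set. For $f$ in this set
$K_f$ has full measure. The compact set $K_j$ of points whose forward orbit
stays in $B_j$ satisfies $f(K_j)\subset K_j$, so the invariant set
$\bigcap_{n\ge0}f^n(K_j)$ has the same volume as $K_j$. Since
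$K_f=\bigcup_jK_j$, almost every full orbit is bounded.

In the same way, every $f$ in the open and dense set
$\mathcal V(B_1,\Vol(B_1)/2)$ has a compact invariant set of positive volume,
and therefore is not ergodic. \hfill$\Box$

\begin{remark}
By the theorem of Forn\ae ss and Sibony, the compact sets $K_j$ have empty
interior for a generic $f$. So in dimension $k\ge k_0$ a generic automorphism
has an increasing sequence of nowhere dense compact invariant sets whose
union has full measure. The dense stable manifolds of \cite{pvw} accumulate
at every point of these sets.
\end{remark}

\begin{thebibliography}{99}

\bibitem{an}
E.~Anders\'en.
\newblock Volume-preserving automorphisms of $\CC^n$.
\newblock {\em Complex Variables Theory Appl.}, 14:223--235, 1990.

\bibitem{al1}
L.~Arosio and F.~L\'arusson.
\newblock Chaotic holomorphic automorphisms of Stein manifolds with the volume
density property.
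\newblock {\em J. Geom. Anal.}, 29:1744--1762, 2019.

\bibitem{al2}
L.~Arosio and F.~L\'arusson.
\newblock Generic conservative dynamics on Stein manifolds with the volume
density property.
\newblock arXiv:2507.23133, 2025.

\bibitem{av}
M.~Atallah and U.~Vishkin.
\newblock Finding Euler tours in parallel.
\newblock {\em J. Comput. System Sci.}, 29:330--337, 1984.

\bibitem{bc}
M.~Ben-Or and R.~Cleve.
\newblock Computing algebraic formulas using a constant number of registers.
\newblock {\em SIAM J. Comput.}, 21:54--58, 1992.

\bibitem{be}
C.~H. Bennett.
\newblock Time/space trade-offs for reversible computation.
\newblock {\em SIAM J. Comput.}, 18:766--776, 1989.

\bibitem{bo}
A.~Borodin.
\newblock On relating time and space to size and depth.
\newblock {\em SIAM J. Comput.}, 6:733--744, 1977.

\bibitem{drs}
B.~Durand, A.~Romashchenko, and A.~Shen.
\newblock Fixed-point tile sets and their applications.
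\newblock {\em J. Comput. System Sci.}, 78:731--764, 2012.

\bibitem{fs}
J.~E. Forn{\ae}ss and N.~Sibony.
\newblock The closing lemma for holomorphic maps.
\newblock {\em Ergodic Theory Dynam. Systems}, 17:821--837, 1997.

\bibitem{fs2}
J.~E. Forn{\ae}ss and N.~Sibony.
\newblock Complex dynamics in higher dimension.
\newblock In {\em Several Complex Variables}, MSRI Publications 37. Cambridge
University Press, 1999.

\bibitem{ga}
P.~G\'acs.
\newblock Reliable computation with cellular automata.
\newblock {\em J. Comput. System Sci.}, 32:15--78, 1986.

\bibitem{kl}
K.~Khodjasteh and D.~A. Lidar.
\newblock Fault-tolerant quantum dynamical decoupling.
\newblock {\em Phys. Rev. Lett.}, 95:180501, 2005.

\bibitem{kv}
K.~Khodjasteh and L.~Viola.
\newblock Dynamically error-corrected gates for universal quantum computation.
\newblock {\em Phys. Rev. Lett.}, 102:080501, 2009.

\bibitem{ma}
G.~A. Margulis.
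\newblock {\em Discrete Subgroups of Semisimple Lie Groups}.
\newblock Springer, Berlin, 1991.

\bibitem{mo}
C.~Moore.
\newblock Generalized shifts: unpredictability and undecidability in dynamical
systems.
\newblock {\em Nonlinearity}, 4:199--230, 1991.

\bibitem{ou}
J.~C. Oxtoby and S.~M. Ulam.
\newblock Measure-preserving homeomorphisms and metrical transitivity.
\newblock {\em Ann. of Math.}, 42:874--920, 1941.

\bibitem{pvw}
H.~Peters, L.~R. Vivas, and E.~F. Wold.
\newblock Attracting basins of volume preserving automorphisms of $\CC^k$.
\newblock {\em Internat. J. Math.}, 19:801--810, 2008. arXiv:math/0610001.

\bibitem{pr}
V.~S. Prasad.
\newblock Ergodic measure preserving homeomorphisms of $\RR^n$.
\newblock {\em Indiana Univ. Math. J.}, 28:859--867, 1979.

\bibitem{sz}
P.~D. Seymour and T.~Zaslavsky.
\newblock Averaging sets: a generalization of mean values and spherical
designs.
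\newblock {\em Adv. in Math.}, 52:213--240, 1984.

\bibitem{vk}
L.~Viola and E.~Knill.
\newblock Robust dynamical decoupling of quantum systems with bounded controls.
\newblock {\em Phys. Rev. Lett.}, 90:037901, 2003.

\end{thebibliography}
\end{document}
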